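\documentclass{article}
\usepackage{amsmath, amssymb, amsfonts}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newenvironment{proof}{\medskip\noindent{\bf Proof.}}{\hfill\rule{.5em}{1em}\bigskip}
\def\CP{\mathbb{CP}}
\def\RP{\mathbb{RP}}
\def\R{\mathbb{R}}
\def\Wil{\mathcal{W}}
\def\Ao{\mathring{A}}
\def\Bo{\mathring{B}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{On Four-Manifolds of\\ Least Willmore Energy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be a compact oriented $4$-manifold with $b_1=0$ and $b_2\neq 0$,
immersed in a sphere of any dimension. We show that its Willmore energy
$\int|\Ao|^4$ is at least $64\pi^2$, and that only the M\"obius images of the
Clifford hypersurface $S^2\times S^2\subset S^5$ attain this value. This proves
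the generalized Willmore conjecture of Guo, Li and Wang for $S^2\times S^2$.
\end{abstract}

\section{Introduction}

Let $f:M^n\to S^N$ be a smooth immersion of a compact connected manifold
without boundary into the unit sphere. Write $g$ for the induced metric, $A$ for
the second fundamental form, $H=\frac1n\tr A$ for the mean curvature vector, and
$\Ao=A-Hg$. The {\em Willmore energy} of $f$ is
\begin{equation}
\Wil(f)=\int_M|\Ao|^n\,d\mu_g .
\label{energy}
\end{equation}
It is invariant under M\"obius transformations of $S^N$ \cite{chen}, and it
vanishes only for round spheres. When $n=2$, it is twice the classical Willmore
functional, minus a topological constant.

After the round spheres, the most symmetric critical points of $\Wil$ are the
hypersurfaces
$$
S^k\Big(\sqrt{\tfrac{n-k}{n}}\Big)\times S^{n-k}\Big(\sqrt{\tfrac kn}\Big)
\subset S^{n+1},\qquad 0<k<n .
$$
Guo, Li and Wang \cite{glw} showed that these are stable. Their {\em generalized
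Willmore conjecture} asserts that each of them minimizes $\Wil$ among all
embeddings $S^k\times S^{n-k}\to S^{n+1}$, and is the only minimizer up to
M\"obius transformations.

For $n=2$ this is the original Willmore conjecture, proved by Marques and Neves
\cite{mn}. To our knowledge, no case with $n>2$ has been settled before. We
prove the case $n=4$, $k=2$, in a form which allows self-intersections,
arbitrary codimension, and much more general topology:

\begin{main}\label{A}
Let $M$ be a smooth compact oriented $4$-manifold with $b_1(M)=0$ and
$b_2(M)\neq0$; for example, $M=S^2\times S^2$. Then every immersion
$f:M\to S^N$ satisfies
$$\Wil(f)\geq 64\pi^2,$$
with equality if and only if $f$ is M\"obius equivalent to the Clifford
embedding.
\end{main}

Here the {\em Clifford embedding} is the inclusion of
$S^2(1/\sqrt2)\times S^2(1/\sqrt2)$ in $S^5$. It is minimal, with $|A|^2=4$ and
volume $4\pi^2$, so its energy is $64\pi^2$. We will also meet the
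{\em Veronese embedding}
$$
\CP_2\to S^7,\qquad [z]\mapsto\sqrt{\tfrac32}\,\big(zz^*-\tfrac13 I\big),
\qquad z\in\mathbb C^3,\ |z|=1,
$$
with values in the trace-free Hermitian $3\times3$ matrices. This is also
minimal with $|A|^2=4$. Its volume is $9\pi^2/2$, so its energy is $72\pi^2$.
We call $f$ {\em M\"obius equivalent} to one of these models if it is obtained
from the model by a reparametrization, a totally geodesic inclusion into $S^N$,
and a M\"obius transformation of $S^N$.

Theorem \ref{A} will be deduced from an inequality involving the Euler
characteristic $\chi$ and the signature $\tau=b_+-b_-$:

\begin{main}\label{B}
Let $M$ be a smooth compact oriented $4$-manifold with $b_+(M)\neq0$. Then every
immersion $f:M\to S^N$ satisfies
$$\Wil(f)\geq 8\pi^2(2\chi+3\tau)(M),$$
with equality if and only if $f$ is M\"obius equivalent to the Clifford
embedding or to the Veronese embedding.
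\end{main}

The proof adapts an idea of Gursky and LeBrun \cite{GL}, which builds on
\cite{G00}. They observe that the modified scalar curvature
$s-2\sqrt6\,|W^+|$ obeys the same conformal transformation law as the scalar
curvature $s$. A Weitzenb\"ock formula controls its sign, and the Gauss--Bonnet
formula converts this information into a sharp integral inequality. We apply
the same reasoning to the family of curvature functions $s-t|\Ao|^2$. At $t=2$
the sign is controlled by a harmonic $2$-form. At $t=-1$ the Gauss equation
forces the opposite sign. We work with the conformal metric singled out by the
value of $t$ at which the sign changes.

The closest earlier result is Gursky's inequality \cite{G98}
$$\int_M|W^+|^2d\mu\geq\frac{4\pi^2}{3}(2\chi+3\tau),$$
valid when $b_+\neq0$ and the Yamabe constant is non-negative. Under that extra
hypothesis, the inequality of Theorem \ref{B} follows from his together with
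Lemma \ref{point} below. For a general immersion, however, the sign of the
Yamabe constant is unknown. Related bounds for the Weyl energy of {\em minimal}
hypersurfaces in $5$-dimensional space forms were recently obtained by Dameno
and Tyrrell \cite{dt}. For homology vanishing theorems under {\em pointwise}
bounds on $A$, see Onti and Vlachos \cite{ov}.

Topological lower bounds for the energy of arbitrary immersions have previously
come from the Morse theory of Chern and Lashof \cite{cl}; see Pinkall
\cite{pink} and Shiohama and Xu \cite{sx}. Even with optimal pointwise
constants, that method gives only $\Wil\geq\frac{128}{3}\pi^2$ on
$S^2\times S^2$, as we will see in Lemma \ref{morse}. This is two thirds of the
true minimum.

We end with some consequences and limitations. Suppose that $M$ is simply
connected and admits an immersion with $\Wil\leq96\pi^2$. Orient $M$ so that
$\tau\geq0$. If $b_2\neq0$, Theorem \ref{B} gives $4+5b_+-b_-<12$, so that
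$b_+=1$ and $b_-\leq1$. By Freedman's theorem \cite{f}, $M$ therefore has one of
only four homeomorphism types: $S^4$, $\CP_2$, $S^2\times S^2$, or
$\CP_2\#\overline{\CP}_2$. In \S\ref{constants} we show that
$\Wil\geq16\pi^2\chi$ on every compact $4$-manifold other than the standard
$S^4$. We also remove the hypothesis $b_1=0$ from Theorem \ref{A}, except for
one pair of Betti numbers. On the other hand, our argument depends on the
$4$-dimensional Gauss--Bonnet formula. It does not decide the conjecture of
Guo, Li and Wang for $S^1\times S^3$, or in any other dimension.

\section{The Curvature of 4-Dimensional Submanifolds}
\label{local}

From now on $n=4$, and we abbreviate
$$a=|\Ao|^2,\qquad\text{so that}\qquad \Wil(f)=\int_Ma^2\,d\mu_g .$$
A choice of orientation splits the $2$-forms as
$\Lambda^2=\Lambda^+\oplus\Lambda^-$. The diagonal blocks of the curvature
operator $\mathcal R$ are then $W^\pm+\frac{s}{12}$, where the Weyl curvatures
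$W^\pm$ are trace-free. We use the norm $|W^\pm|^2=\tr(W^\pm)^2$.

Identify $2$-forms with skew-symmetric endomorphisms of $TM$. At any point,
$\Lambda^+$ then has a basis of orthogonal complex structures $J_1,J_2,J_3$
satisfying the quaternion relations. There is a similar basis $K_1,K_2,K_3$ of
$\Lambda^-$, and every $J_i$ commutes with every $K_p$. The sixteen
endomorphisms $I$, $J_i$, $K_p$, $J_iK_p$ are mutually orthogonal, each with
squared Hilbert--Schmidt norm $4$. The products $J_iK_p$ span the trace-free
symmetric endomorphisms.

Choose an orthonormal basis $\{\nu_\alpha\}$ of the normal space. Write the
corresponding shape operators as $H^\alpha I+S^\alpha$, where
$$S^\alpha=\sum_{i,p}C^\alpha_{ip}\,J_iK_p .$$
The matrix
\begin{equation}
G_{ij}=\sum_{\alpha,p}C^\alpha_{ip}C^\alpha_{jp}
\label{gram}
\end{equation}
defines a non-negative symmetric endomorphism $G$ of $\Lambda^+$, with
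$\tr G=a/4$. It determines the self-dual Weyl curvature.

\begin{lemma}\label{point}
For any immersion of an oriented $4$-manifold in $S^N$,
\begin{equation}
s+a=12\,(1+|H|^2)\qquad\text{and}\qquad W^+=2G-\frac a6\,I .
\label{gauss}
\end{equation}
Consequently,
\begin{equation}
|W^+|^2\leq\frac{a^2}{6},
\label{weyl}
\end{equation}
with equality exactly where $G$ has rank at most one, and the eigenvalues of
$W^+$ are at most $a/3$. The same bounds hold for $W^-$.
\end{lemma}

\begin{proof}
The Gauss equation says that
$$
\mathcal R(\omega)=(1+|H|^2)\,\omega
+\sum_\alpha H^\alpha(S^\alpha\omega+\omega S^\alpha)
+\sum_\alpha S^\alpha\omega S^\alpha .
$$
Choose the $J_i$ so that $G$ is diagonal, and take $\omega=J_k$. Since
$J_iJ_k+J_kJ_i=-2\delta_{ik}I$, the middle sum lies in $\Lambda^-$. The last
sum is
$$\sum C^\alpha_{ip}C^\alpha_{jq}\;J_iJ_kJ_j\,K_pK_q ,$$
and its terms with $p\neq q$ are orthogonal to $\Lambda^+$. Now $J_iJ_kJ_i$
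equals $-J_k$ if $i=k$, and $J_k$ otherwise. The terms with $p=q$ therefore add
up to
$$-\sum_iG_{ii}\,J_iJ_kJ_i=(2G_{kk}-\tr G)\,J_k .$$
Hence
$$W^++\frac{s}{12}\,I=\Big(1+|H|^2-\frac a4\Big)I+2G .$$
The trace and the trace-free part of this equation give (\ref{gauss}).

Because $G\geq0$, we have $|G|^2\leq(\tr G)^2$, with equality if and only if
$G$ has rank at most one. Thus
$$
|W^+|^2=4\Big(|G|^2-\frac13(\tr G)^2\Big)\leq\frac83(\tr G)^2=\frac{a^2}{6}.
$$
The eigenvalues of $G$ are at most $a/4$, so those of $W^+$ are at most $a/3$.
Reversing the orientation gives the bounds for $W^-$.
\end{proof}

To bring in the topology, we use the Gauss--Bonnet and signature formul{\ae}
\cite{bes} in the form
\begin{align}
4\pi^2(2\chi+3\tau)&=\int_M\Big[2|W^+|^2+\frac{s^2}{24}
-\frac{|\mathring r|^2}{2}\Big]d\mu,\label{gb}\\
12\pi^2\tau&=\int_M\big[|W^+|^2-|W^-|^2\big]d\mu.\label{sig}
\end{align}
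Here $\mathring r$ is the trace-free Ricci tensor, and the integrals may be
computed with any metric on $M$. Combining (\ref{sig}) with Lemma \ref{point}
already shows that
\begin{equation}
\Wil(f)\geq72\pi^2|\tau| .
\label{tau}
\end{equation}

A second elementary bound comes from the method of Chern and Lashof \cite{cl}.
It will be needed only in \S\ref{constants}, where the explicit constant
matters.

\begin{lemma}\label{morse}
Let $M$ be a compact $4$-manifold, with Betti numbers $b_k$ taken over any
field. Then every immersion $f:M\to S^N$ satisfies
$$\Wil(f)\geq\frac{64\pi^2}{9}\,(b_1+3b_2+b_3).$$
\end{lemma}

\begin{proof}
Let $T$ be an invertible symmetric $4\times4$ matrix of index $k$, where
$1\leq k\leq3$. Let $-x$ and $y$ be the averages of its negative and its
positive eigenvalues. Then
$$
|\det T|\leq x^ky^{4-k}\leq\frac{k^k(4-k)^{4-k}}{256}(x+y)^4,\qquad
|\mathring T|^2\geq\frac{k(4-k)}{4}(x+y)^2 .
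$$
Thus $|\mathring T|^4\geq c_k|\det T|$, where $c_2=16$ and $c_1=c_3=16/3$.

Stereographic projection preserves the energy, so we may regard $f$ as an
immersion into $\R^N$. For almost every $v\in\R^N$, the height function
$\langle v,f\rangle$ is a Morse function. Its critical points are those where
$v$ is normal, and its Hessian there is $A_v=\langle A,v\rangle$. It has
$m_k(v)\geq b_k$ critical points of index $k$.

The map $(p,\nu)\mapsto\nu$ from the normal bundle to $\R^N$ has Jacobian
$|\det A_\nu|$. Averaging over a standard Gaussian vector $v$, we obtain from
the area formula
$$
\sum_{k=1}^3c_kb_k\leq\mathbb E\sum_{k=1}^3c_km_k(v)
\leq\frac{1}{4\pi^2}\int_M\mathbb E\,|\Ao_\nu|^4\,d\mu ,
$$
where $\nu$ is a standard Gaussian vector in the normal space. But
$\nu\mapsto|\Ao_\nu|^2$ is a non-negative quadratic form of trace $a$, so
$\mathbb E\,|\Ao_\nu|^4\leq3a^2$. The claim follows.
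\end{proof}

\section{$L^4$ Curvature Estimates}
\label{global}

Lemma \ref{point} bounds the Weyl term in (\ref{gb}) by the Willmore energy. No
such bound holds for the scalar curvature term of the induced metric, since $s$
involves $H$. We will therefore evaluate (\ref{gb}) on another metric in the
same conformal class. This metric is not required to be induced by any
immersion into the sphere.

For $\hat g=u^2g$, with $u$ smooth and positive, set $a_{\hat g}=u^{-2}a$. Then
$$\int_Ma_{\hat g}^2\,d\mu_{\hat g}=\Wil(f).$$
As endomorphisms, $W^\pm_{\hat g}=u^{-2}W^\pm_g$. The bounds on $W^\pm$ in
Lemma \ref{point} therefore hold for $\hat g$, with $a_{\hat g}$ in place of
$a$.

In analogy with \cite{GL}, we introduce the operators
$$\diamondsuit_t=6\Delta+s-ta,\qquad t\in\R,$$
where $\Delta=d^*d$ is the positive Laplacian of $g$. The transformation law
$s_{\hat g}=u^{-3}(6\Delta u+su)$ implies that
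$s_{\hat g}-ta_{\hat g}=u^{-3}\diamondsuit_tu$.

Let $\lambda(t)$ be the lowest eigenvalue of $\diamondsuit_t$. Its variational
characterization shows that it is continuous in $t$. Taking $u$ to be a
corresponding positive eigenfunction, we obtain a conformal metric with
\begin{equation}
s_{\hat g}-t\,a_{\hat g}=\lambda(t)\,u^{-2}.
\label{eigen}
\end{equation}

\begin{lemma}\label{bochner}
Suppose that $M$ is compact and oriented, with $b_+\neq0$. Then
$\lambda(2)\leq0$. Moreover, any conformal metric $\hat g$ with
$s_{\hat g}=2a_{\hat g}$ is K\"ahler, with a self-dual K\"ahler form.
\end{lemma}

\begin{proof}
Let $\omega\not\equiv0$ be a closed self-dual $2$-form. It is harmonic for every
$\hat g$ conformal to $g$. The Weitzenb\"ock formula \cite{bes} for such a
metric reads
$$\nabla^*\nabla\omega-2W^+(\omega)+\frac s3\,\omega=0 .$$
The eigenvalues of $W^+_{\hat g}$ are at most $a_{\hat g}/3$, so integration
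gives
$$
\int_M\Big[|\nabla\omega|^2+\frac13(s_{\hat g}-2a_{\hat g})|\omega|^2\Big]
d\mu_{\hat g}\leq0 .
$$
By (\ref{eigen}), this rules out $\lambda(2)>0$. If $s_{\hat g}=2a_{\hat g}$, it
shows that $\omega$ is parallel, and so is a constant multiple of a K\"ahler
form for $\hat g$.
\end{proof}

The Gauss equation supplies a bound in the opposite direction:

\begin{lemma}\label{gauge}
Suppose that $M$ is compact and that $\lambda(2)\leq0$. Then $\Wil(f)>0$, and
there are a number $t\in(-1,2]$ and a smooth conformal metric $\hat g$ such that
$s_{\hat g}=t\,a_{\hat g}$.
\end{lemma}

\begin{proof}
By (\ref{gauss}), $\diamondsuit_{-1}=6\Delta+12(1+|H|^2)$, so
$\lambda(-1)\geq12$. In particular, $\lambda$ is not constant, so
$a\not\equiv0$. By continuity, $\lambda(t)=0$ for some $t\in(-1,2]$, and
(\ref{eigen}) provides the metric.
\end{proof}

In this metric, both positive terms of (\ref{gb}) are controlled by the energy.

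\begin{thm}\label{gap}
Let $f:M\to S^N$ be an immersion of a compact oriented $4$-manifold, and suppose
that $\lambda(2)\leq0$. Then
$$\Wil(f)\geq8\pi^2(2\chi+3\tau).$$
If equality holds, then $G$ has rank one everywhere, and $g$ is conformal to an
Einstein metric $\hat g$ with $s_{\hat g}=2a_{\hat g}=8$.
\end{thm}

\begin{proof}
Apply (\ref{gb}) to the metric of Lemma \ref{gauge}. By (\ref{weyl}),
\begin{align*}
4\pi^2(2\chi+3\tau)
&\leq\Big(\frac13+\frac{t^2}{24}\Big)\Wil(f)
-\frac12\int_M|\mathring r_{\hat g}|^2d\mu_{\hat g}\\
&\leq\frac12\,\Wil(f),
\end{align*}
because $t^2\leq4$.

Suppose that equality holds. Since $\Wil(f)>0$ and $t>-1$, we must have $t=2$.
Furthermore, $\mathring r_{\hat g}=0$, and equality holds in (\ref{weyl}) at
every point. Thus $\hat g$ is Einstein, and $s_{\hat g}=2a_{\hat g}$ is
constant. This constant is positive because $a\not\equiv0$, and we can rescale
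$\hat g$ to make it $8$. Finally, $a>0$ everywhere, so $G$ has rank exactly one.
\end{proof}

The hypothesis $\lambda(2)\leq0$ does not involve the orientation, so we obtain:

\begin{cor}\label{both}
Under the hypotheses of Theorem \ref{gap},
$$\Wil(f)\geq8\pi^2(2\chi+3|\tau|)\geq16\pi^2\chi .$$
\end{cor}

\section{The Main Theorems}

It remains to identify the immersions for which equality holds. We do this by
lifting to the light cone, where the auxiliary metric $\hat g$ becomes an
induced metric. The use of the Codazzi equation below follows an argument of
Ferus \cite{ferus} for K\"ahler submanifolds of Euclidean space.

\begin{lemma}\label{rigid}
Let $f:M\to S^N$ be an immersion of a compact $4$-manifold. Suppose that
$\hat g=u^2g$ is K\"ahler--Einstein, with $s_{\hat g}=2a_{\hat g}=8$. Then $f$
is M\"obius equivalent to the Clifford embedding or to the Veronese embedding.
\end{lemma}

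\begin{proof}
Orient $M$ by its complex structure $J$, and take $J_1=J$. The K\"ahler form is
an eigenvector of $W^+_{\hat g}$ with eigenvalue $s_{\hat g}/6$, and hence of
$W^+_g$ with eigenvalue $a/3$. By (\ref{gauss}), this means that
$G_{11}=a/4=\tr G$. So $G_{22}=G_{33}=0$, and (\ref{gram}) shows that
$S^\alpha=J\sum_pC^\alpha_{1p}K_p$. It follows that
\begin{equation}
\Ao(JY,JZ)=\Ao(Y,Z)\qquad\text{and}\qquad\sum_\alpha(S^\alpha)^2=\frac a4\,I .
\label{type}
\end{equation}

Give $\R\oplus\R^{N+1}$ the Minkowski inner product of signature
$(-,+,\dots,+)$, and consider the map
$$X=u\,(1,f).$$
This is an isometric immersion of $(M,\hat g)$ into the future light cone. Let
$B=\hat\nabla dX=h\hat g+\Bo$ be its second fundamental form in Minkowski space,
where $\Bo$ is trace-free. Differentiating $\langle X,X\rangle=0$ twice shows
that $X$ is normal and that $\langle B,X\rangle=-\hat g$. In particular,
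$\langle h,X\rangle=-1$.

The formula for the Levi-Civita connection of $u^2g$ gives
$$
B=u\,(0,A-gf)+\big(\nabla du-2u^{-1}du\otimes du\big)(1,f)+g\,dX(\nabla\log u).
$$
Taking trace-free parts, we find that
\begin{equation}
\Bo=u\,(0,\Ao)+\phi\,X
\label{lift}
\end{equation}
for some trace-free symmetric $2$-tensor $\phi$.

The vector $X$ is null and orthogonal to $(0,\Ao)$. So, for a
$\hat g$-orthonormal frame $\{e_i\}$, equations (\ref{type}) and (\ref{lift})
yield
$$\sum_i\langle\Bo(Y,e_i),\Bo(Z,e_i)\rangle=\frac a4\,g(Y,Z)=\hat g(Y,Z).$$
The Ricci tensor of $\hat g$ is $2\hat g$, so the contracted Gauss equation for
$X$ becomes
$$2\hat g=3\langle h,h\rangle\,\hat g+2\langle h,\Bo\rangle-\hat g .$$
Separating the trace from the trace-free part, we conclude that
\begin{equation}
\langle h,h\rangle=1\qquad\text{and}\qquad\langle h,\Bo\rangle=0 .
\label{umb}
\end{equation}
Pairing (\ref{lift}) with $h$ now gives $\phi=u\langle h,(0,\Ao)\rangle$. By
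(\ref{type}), $\phi$ is therefore $J$-invariant, and so is $B$.

Let $T$ be the covariant derivative of $B$, formed with $\hat\nabla$ and the
normal connection. The Codazzi equation says that $T$ is totally symmetric.
Since $J$ is parallel, moving $J$ from one argument of $T$ to another changes
the sign. Hence
$$T(JY,Z,V)=-T(Y,JZ,V)=T(Y,Z,JV)=-T(JY,Z,V),$$
and $T=0$. This has two consequences. First, by the Gauss equation, $\hat g$ is
locally symmetric. Second, $h$ is parallel in the normal bundle. Its shape
operator is the identity by (\ref{umb}), so $dh=-dX$.

Thus $v=X+h$ is a constant vector, with
$\langle v,v\rangle=\langle v,X\rangle=-1$. It is therefore a future-pointing
unit timelike vector, and an orthochronous Lorentz transformation carries it to
$(1,0)$. This transformation replaces $f$ by a M\"obius image $\tilde f$, and
$X$ by $(1,\tilde f)$. So $\tilde f$ is an isometric immersion of $(M,\hat g)$
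into $S^N$. Moreover, the equation $\tr B=4h=4(v-X)$ becomes
\begin{equation}
\Delta_{\hat g}\tilde f=4\tilde f .
\label{first}
\end{equation}

A compact K\"ahler manifold with positive Ricci curvature is simply connected
\cite{kob}. Hence $(M,\hat g)$ is a Hermitian symmetric space of compact type
and complex dimension $2$, with Ricci tensor $2\hat g$. It is therefore
isometric to $S^2\times S^2$ or $\CP_2$, with the metric induced by the Clifford
or Veronese embedding $f_0$. In both cases, $4$ is the first positive eigenvalue
of the Laplacian, and its eigenspace is spanned by the components of $f_0$. By
(\ref{first}), $\tilde f=L\circ f_0$ for some linear map $L$.

Since $\tilde f$ and $f_0$ are both isometric, the quadratic form
$q(w)=|Lw|^2-|w|^2$ vanishes on every vector that is tangent to the image of
$f_0$ at some point. In the Clifford case, every vector of $\R^3\oplus\R^3$ has
this property. In the Veronese case, every Hermitian matrix with eigenvalues
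$(c,-c,0)$ has it. The trace-free Hermitian matrices which are diagonal in a
given unitary basis form a plane, and $q$ vanishes on three distinct lines in
this plane. So $q$ vanishes on each such plane, and these planes cover the whole
space.

In either case $q=0$. Thus $L$ is a linear isometric embedding, as required.
\end{proof}

We can now prove the results announced in the introduction.

\setcounter{main}{1}
\begin{main}
Let $M$ be a smooth compact oriented $4$-manifold with $b_+(M)\neq0$. Then every
immersion $f:M\to S^N$ satisfies
$$\Wil(f)\geq 8\pi^2(2\chi+3\tau)(M),$$
with equality if and only if $f$ is M\"obius equivalent to the Clifford
embedding or to the Veronese embedding.
\end{main}

\begin{proof}
Lemma \ref{bochner} gives $\lambda(2)\leq0$, so the inequality follows from
Theorem \ref{gap}. If equality holds, that theorem provides a conformal Einstein
metric with $s_{\hat g}=2a_{\hat g}=8$. This metric is K\"ahler by Lemma
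\ref{bochner}, and Lemma \ref{rigid} identifies $f$.

Conversely, the two models have energies $64\pi^2$ and $72\pi^2$, while
$2\chi+3\tau$ equals $8$ for $S^2\times S^2$ and $9$ for $\CP_2$.
\end{proof}

\setcounter{main}{0}
\begin{main}
Let $M$ be a smooth compact oriented $4$-manifold with $b_1(M)=0$ and
$b_2(M)\neq0$. Then every immersion $f:M\to S^N$ satisfies
$$\Wil(f)\geq 64\pi^2,$$
with equality if and only if $f$ is M\"obius equivalent to the Clifford
embedding.
\end{main}

\begin{proof}
Choose the orientation so that $b_+\geq b_-$. Then $b_+\geq1$, and
$$2\chi+3\tau=4+5b_+-b_-\geq4+4b_+\geq8 .$$
Theorem \ref{B} therefore gives $\Wil(f)\geq64\pi^2$. If $\Wil(f)=64\pi^2$, then
equality holds in Theorem \ref{B}. The Veronese embedding is excluded because
its energy is $72\pi^2$.
\end{proof}

\section{Willmore Constants}
\label{constants}

For a smooth compact $4$-manifold $M$, let $\beta(M)$ be the infimum of $\Wil$
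over all immersions of $M$ into spheres of all dimensions. This number is a
diffeomorphism invariant, which we call the {\em Willmore constant} of $M$. We
have $\beta(S^4)=0$, and Theorem \ref{B} shows that
$$\beta(S^2\times S^2)=64\pi^2,\qquad\beta(\CP_2)=72\pi^2 .$$

The estimates of \S\ref{global} also apply when there are no harmonic $2$-forms,
because the alternative $\lambda(2)>0$ severely restricts the topology. As a
result, $\beta(M)\geq16\pi^2\chi(M)$ with a single exception.

\begin{thm}\label{euler}
Let $M$ be a smooth compact $4$-manifold, orientable or not, which is not
diffeomorphic to $S^4$. Then every immersion $f:M\to S^N$ satisfies
$$\Wil(f)\geq16\pi^2\chi(M),$$
with equality if and only if $f$ is M\"obius equivalent to the Clifford
embedding.
\end{thm}

\begin{proof}
The Clifford embedding gives equality. So suppose that $\Wil(f)\leq16\pi^2\chi$;
we must show that $f$ is M\"obius equivalent to it. Since $M$ is not a sphere,
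$\Wil(f)>0$, and hence $\chi>0$.

Assume first that $\lambda(2)>0$. By (\ref{eigen}) and Lemma \ref{point}, there
is then a conformal metric for which all the eigenvalues of $W^\p m$ are less than
$s/6$. In dimension four, this is the condition of positive isotropic curvature
\cite{mm}. A theorem of Chen, Tang and Zhu \cite{ctz} states that a compact
$4$-manifold with such a metric is diffeomorphic to a connected sum of copies of
$S^4$, $\RP^4$, and compact isometric quotients of $S^3\times\R$. These summands
have Euler characteristics $2$, $1$ and $0$. As $\chi>0$ and $M$ is not
diffeomorphic to $S^4$, we must have $M\cong\RP^4$. But then Lemma \ref{morse},
with $\mathbb Z_2$ coefficients, gives
$\Wil(f)\geq\frac{320}{9}\pi^2>16\pi^2\chi$, a contradiction.

Thus $\lambda(2)\leq0$. If $M$ is not orientable, pass to its oriented double
cover. This doubles both $\Wil$ and $\chi$. It leaves $\lambda(2)$ unchanged,
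because a positive eigenfunction lifts to a positive eigenfunction. Corollary
\ref{both} now shows that $\tau=0$ and that equality holds in Theorem \ref{gap}.
So $G$ has rank one, and there is a conformal Einstein metric with $s=8$ and
$|W^+|^2=s^2/24$ at every point.

The gap theorem of Gursky and LeBrun \cite[Theorem 1]{GL} states that a compact
oriented Einstein $4$-manifold with $s>0$ and $W^+\not\equiv0$ satisfies
$\int|W^+|^2d\mu\geq\int\frac{s^2}{24}d\mu$, with equality only if
$\nabla W^+\equiv0$. Our Einstein metric therefore has parallel $W^+$. By
(\ref{gauss}), the largest eigenvalue of $W^+$ is simple, so its eigenspaces
form a parallel line bundle. After passing to a further double cover if
necessary, we obtain a non-zero parallel self-dual $2$-form.

We have thus found a finite cover of $M$ with $b_+\neq0$ and $\tau=0$, on which
the lift of $f$ gives equality in Theorem \ref{B}. This lift is M\"obius
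equivalent to the Clifford embedding. In particular, it is injective, so the
covering is trivial.
\end{proof}

When $b_1$ is large, the Euler characteristic is negative, and Theorem
\ref{euler} gives no information. In that range, however, Lemma \ref{morse}
becomes effective. Together, the two methods remove the hypothesis $b_1=0$ from
Theorem \ref{A} in all cases but one.

\begin{thm}\label{betti}
Let $M$ be a smooth compact oriented $4$-manifold with $b_2\neq0$ and
$(b_1,b_2)\neq(1,2)$. Then every immersion $f:M\to S^N$ satisfies
$\Wil(f)\geq64\pi^2$, with equality if and only if $f$ is M\"obius equivalent to
the Clifford embedding.
\end{thm}

\begin{proof}
Suppose that $\Wil(f)\leq64\pi^2$. By (\ref{tau}), $\tau=0$, so $b_2$ is even.
Lemma \ref{morse} and Poincar\'e duality give $3b_2+2b_1\leq9$. Hence $b_2=2$
and $b_1\leq1$. The case $b_1=1$ has been excluded, so Theorem \ref{A} applies.
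\end{proof}

In the excluded case, which includes $(S^2\times S^2)\#(S^1\times S^3)$, Lemma
\ref{morse} gives $\beta(M)\geq\frac{512}{9}\pi^2$. We expect that
$\beta(M)>64\pi^2$ here too, but have not proved it.

\begin{thebibliography}{99}

\bibitem{bes} A.~L. Besse, {\em Einstein Manifolds}, Springer-Verlag, 1987.

\bibitem{ctz} B.-L. Chen, S.-H. Tang and X.-P. Zhu, Complete classification of
compact four-manifolds with positive isotropic curvature, {\em J. Differential
Geom.} 91 (2012), 41--80.

\bibitem{chen} B.-Y. Chen, Some conformal invariants of submanifolds and their
applications, {\em Boll. Un. Mat. Ital.} (4) 10 (1974), 380--385.

\bibitem{cl} S.-S. Chern and R.~K. Lashof, On the total curvature of immersed
manifolds, II, {\em Michigan Math. J.} 5 (1958), 5--12.

\bibitem{dt} D. Dameno and A.~J. Tyrrell, Topological and rigidity results for
four-dimensional hypersurfaces in space forms, arXiv:2603.03775.

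\bibitem{ferus} D. Ferus, Symmetric submanifolds of Euclidean space, {\em Math.
Ann.} 247 (1980), 81--93.

\bibitem{f} M.~H. Freedman, The topology of four-dimensional manifolds, {\em J.
Differential Geom.} 17 (1982), 357--453.

\bibitem{glw} Z. Guo, H. Li and C. Wang, The second variational formula for
Willmore submanifolds in $S^n$, {\em Results Math.} 40 (2001), 205--225.

\bibitem{G98} M.~J. Gursky, The Weyl functional, de Rham cohomology, and
K\"ahler--Einstein metrics, {\em Ann. of Math.} 148 (1998), 315--337.

\bibitem{G00} M.~J. Gursky, Four-manifolds with $\delta W^+=0$ and Einstein
constants of the sphere, {\em Math. Ann.} 318 (2000), 417--431.

\bibitem{GL} M.~J. Gursky and C. LeBrun, On Einstein manifolds of positive
sectional curvature, {\em Ann. Global Anal. Geom.} 17 (1999), 315--328.

\bibitem{kob} S. Kobayashi, On compact K\"ahler manifolds with positive definite
Ricci tensor, {\em Ann. of Math.} 74 (1961), 570--574.

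\bibitem{mn} F.~C. Marques and A. Neves, Min-max theory and the Willmore
conjecture, {\em Ann. of Math.} 179 (2014), 683--782.

\bibitem{mm} M.~J. Micallef and J.~D. Moore, Minimal two-spheres and the
topology of manifolds with positive curvature on totally isotropic two-planes,
{\em Ann. of Math.} 127 (1988), 199--227.

\bibitem{ov} C.-R. Onti and Th. Vlachos, Homology vanishing theorems for pinched
submanifolds, {\em J. Geom. Anal.} 32 (2022).

\bibitem{pink} U. Pinkall, Inequalities of Willmore type for submanifolds,
{\em Math. Z.} 193 (1986), 241--246.

\bibitem{sx} K. Shiohama and H. Xu, Lower bound for $L^{n/2}$ curvature norm and
its application, {\em J. Geom. Anal.} 7 (1997), 377--386.

\end{thebibliography}

\end{document}
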